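# A three-point theorem for limit points of normalized prime gaps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $J$ be the set of limit points of $(p_{n+1}-p_n)/\log p_n$. We prove that among any three distinct real numbers, some two differ by an element of $J$. This was known for four numbers. For two numbers it is Erdős's conjecture $J=[0,\infty]$, which lies beyond the parity barrier. We deduce that $J$ fills at least half of every interval $[0,T]$ and has lower density at least $2/3$. We also show that at least $31\%$ of the even numbers, in logarithmic density, occur infinitely often as gaps between consecutive primes.

## 1. Introduction

Erdős [E1] conjectured that $J=[0,\infty]$. Westzynthius proved that $\infty\in J$, and Goldston, Pintz and Yıldırım [GPY] proved that $0\in J$. Erdős and Ricci showed that $J$ has positive measure.

Banks, Freiberg and Maynard [BFM] proved that
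$$\{\beta_j-\beta_i: 1\le i<j\le r\}\cap J\ne\emptyset\qquad\text{for all real }\beta_1<\dots<\beta_r \tag{1}$$
holds with $r=9$. Pintz [Pi] obtained $r=5$. The best previous result is Merikoski's $r=4$ [Me], which gives $\operatorname{meas}(J\cap[0,T])\ge T/3$.

These proofs use a sieve upper bound for prime pairs that is $A$ times the expected count. As Merikoski explains, that approach needs $A<3$ to reach $r=3$. It needs $A<2$, which the parity principle forbids, to reach $r=2$. Even for unweighted twin primes, Pascadi's bound is only $A=3.203$ [P2]. We reach $r=3$ without using a bound for prime pairs.

**Theorem 1.** *Statement (1) holds with $r=3$. Equivalently, for all $s,t>0$, at least one of $s$, $t$, $s+t$ belongs to $J$.*

For example, at least one of $1$ and $2$ is a limit point.

**Corollary 2.** *We have $\operatorname{meas}(J\cap[0,T])\ge T/2$ for every $T>0$. Moreover, uniformly for $X\ge0$,*
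$$\operatorname{meas}(J\cap[X,X+T])\ge(2/3-o(1))T\qquad(T\to\infty).$$

Call $h$ a *Polignac number* if $p_{n+1}-p_n=h$ infinitely often. Pintz showed that these numbers have positive lower density. Granville, Kane, Koukoulopoulos and Lemke Oliver [GKKL] obtained lower density $1/177$ among the even numbers when the primes need not be consecutive.

**Theorem 3.** *The Polignac numbers have lower logarithmic density at least $0.31$ among the even numbers.*

All these results are unconditional. Erdős's full conjecture remains open.

**The method.** We use the sign-changing weight
$$\nu(n)=\Big(\sum_{a\mid n}\mu(a)\Big(1-\frac{\log a}{\log x^{1/8}}\Big)_+\Big)\Big(\sum_{d\mid n}\mu(d)\Big(1-\frac{\log d}{\log x^{1/2}}\Big)_+\Big).$$
It equals $1$ at primes $n\asymp x$. Relative to the primes, it has total mass $2$, and its negative part has mass $M^-<1/3$ (Section 2). Although its level is $x^{5/8}$, its pair correlations can be evaluated after a slight truncation (Section 3).

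Under Maynard–Tao weights, the sum of $\nu$ over a large block of shifts is therefore nearly constant. If the block contains a prime with probability $P$, this forces $1\le 2P+M^-$ up to a small error. Hence $P>1/3$, and two of three blocks must sometimes contain primes simultaneously (Section 4).

The block framework is that of [BFM]. Variances of sieve weights in very short intervals were studied by Friedlander [F] and Matomäki [Mat]. Paying separately for the integers on which a sieve inequality fails is in the spirit of Chen's switching principle. The deepest input is Pascadi's refinement [P1] of the Kloosterman sum estimates of Deshouillers and Iwaniec [DI].

We write $t_+=\max(t,0)$, $f^-=(-f)_+$ and $e(t)=e^{2\pi it}$. The notation $n\sim N$ means $N<n\le2N$. Fix a smooth $\Phi\ge0$ supported in $[1,2]$ with $\int\Phi=1$.

## 2. The sieve weight

### 2.1. Partitions

We model an integer near $x$ by the numbers $8\log p/\log x$ for its prime factors $p$. A *partition* $\tau$ is a finite multiset of positive reals, with sum $|\tau|$ and $\#\tau$ parts. Define a measure $m_y$ on the partitions of $y$ by
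$$\int g\,dm_y=\sum_{k\ge1}\frac1{k!}\int_{a_1+\dots+a_k=y}g(\{a_1,\dots,a_k\})\frac{da_1\cdots da_{k-1}}{a_1\cdots a_k}.$$
Put $m=8m_8$, so that the one-part partition has mass $1$. Define
$$B_\tau(t)=\sum_{S\subseteq\tau}(-1)^{\#S}(t-|S|)_+.$$
Then $B_{\tau\cup\{a\}}(t)=B_\tau(t)-B_\tau(t-a)$. If $\#\tau\ge2$, then $\sum_S(-1)^{\#S}(t-|S|)=0$. Taking complements therefore gives
$$B_\tau(|\tau|-t)=(-1)^{\#\tau}B_\tau(t),\qquad B_\tau(t)=0\ \text{ for }t\notin(0,|\tau|). \tag{2}$$
A partition is *even* or *odd* according to the parity of $\#\tau$.

**Lemma 4.** *For $0\le s,t\le y$,*
$$\int_{\rm even}B(s)B(t)\,dm_y=\frac{\min(s,t)-(s+t-y)_+}{2},$$
$$\int_{\rm odd}B(s)B(t)\,dm_y=\frac{\min(s,t)+(s+t-y)_+}{2}.$$

*Proof.* Put $B[f](\tau)=\int_0^y f(t)B_\tau'(t)\,dt$. We show that, for $f,g\in L^2[0,y]$,
$$\int B[f]B[g]\,dm_y=\int_0^yfg,\qquad \int(-1)^{\#\tau}B[f]B[g]\,dm_y=-\int_0^yf(t)g(y-t)\,dt. \tag{3}$$
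Take $f=ze^{-zt}$ and $g=we^{-wt}$ with $z,w>0$. Then $B[f]=\prod_{a\in\tau}(1-e^{-za})$. The Laplace transforms in $y$ of the two left sides are
$$\exp\Big(\pm\int_0^\infty(1-e^{-za})(1-e^{-wa})e^{-\zeta a}\frac{da}a\Big)-1=\Big(\frac{(\zeta+z)(\zeta+w)}{\zeta(\zeta+z+w)}\Big)^{\pm1}-1.$$
These equal $zw/(\zeta(\zeta+z+w))$ and $-zw/((\zeta+z)(\zeta+w))$, which are the transforms of the right sides. Both sides are continuous in $y$, so (3) holds for exponentials.

The span of the exponentials is dense in $L^2[0,y]$, and $f\mapsto B[f](\tau)$ is continuous for each $\tau$. Hence (3) holds in general. Now take $f$ and $g$ to be the indicators of $[0,s]$ and $[0,t]$. ∎

### 2.2. The negative mass

**Proposition 5.** *The function $\nu=B(1)B(4)/4$ satisfies*
$$\int\nu\,dm=2,\qquad\int\nu^-\,dm<0.3332.$$

The first assertion follows from Lemma 4. The rest of this section proves the second.

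Put $u=B(1)$ and $v=B(4)/2$. If $\#\tau\le2$, then $\nu\ge0$. If $\#\tau\ge3$, then (2) shows that $v=0$ when $\tau$ is odd or has a part exceeding $4$. So $\nu^-$ is supported on the set $\mathcal E$ of even partitions with all parts less than $4$. We have
$$8\nu^-=(u-v)^2-\Delta,\qquad \Delta:=(|u|-|v|)^2.$$

By Lemma 4, $\int_{\rm even}(u-v)^2dm=4$. Up to a null set, an even partition outside $\mathcal E$ consists of a part $8-y$ and an odd partition of $y<4$. On the latter, $B(4)=B(y)$. Lemma 4 shows that $\int_{\rm odd}(u-v)^2dm_y$ equals $y/4$ for $y<1$, and $|y-2|/4$ for $1<y<4$. Hence
$$\int_{\mathcal E}(u-v)^2dm=4-\int_0^1\frac{2y\,dy}{8-y}-\int_1^4\frac{2|y-2|\,dy}{8-y}=8-16\log\tfrac87-12\log\tfrac97<2.8478.$$
It therefore suffices to prove
$$\int_{\mathcal E}\Delta\,dm\ge0.1828. \tag{4}$$

### 2.3. Proof of (4)

Call a part *small* if it is less than $1$, and *large* otherwise. Let $s$ be the partition formed by the small parts, and put $\sigma=|s|$. Then $u=B_s(1)$. If $s$ is nonempty and the large parts are $b_1,\dots,b_j$, then
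$$dm=8\,d\sigma\,dm_\sigma(s)\,\frac{db_1\cdots db_{j-1}}{j!\,b_1\cdots b_j}.$$
For even $\tau$ with $\#s\ge2$ and $\sigma<2$, formula (2) gives
$$v=\begin{cases}-B_s(4-b_1),&j=2,\\ -\sum_iB_s(4-b_i),&j=3,\\ v_0-\sum_iB_s(4-b_i),&j=4,\end{cases}\qquad v_0:=\sum_{i=2}^4B_s(4-b_1-b_i). \tag{5}$$
If $\tau\in\mathcal E$ has four parts, with smallest part $a$ and largest part $4-\xi$, then
$$v=-\min(a,\xi). \tag{6}$$
Indeed, (2) gives $v=-B_{\tau'}(\xi)$, where $\tau'$ omits the largest part, and $\xi$ is at most the second smallest part.

We integrate $\Delta$ over seven disjoint families. "Jensen" refers to the inequality $\int PD\ge D(\bar z)\int P$, where $P\ge0$ has centroid $\bar z$ and $D$ is convex. Each $D$ below is a product of negative powers of positive affine functions, and so is convex.

**(A) Four large parts and no small part.** The $m_y$-measure of the partitions into two large parts is $\log(y-1)/y$. For three large parts it is $I(y)/y$, where $I(y)=\int_2^{y-1}\log(t-1)\,dt/t$. We have $I(4)=0.1472\ldots$ and $I'\ge0.231$ on $[4,5]$. By (6), the range $\xi<1$ contributes
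$$8\int_0^1\frac{(1-\xi)^2I(4+\xi)}{16-\xi^2}\,d\xi\ge\frac12\Big(\frac{0.147}3+\frac{0.231}{12}\Big)>0.0341.$$
For $1<t<2$, the condition $\min(a,\xi)>t$ says that all four parts lie in $(t,4-t)$. This region has volume $\frac{16}3(2-t)^3$, and the density is at least $8/(24\cdot2^4)$. So the range $\xi>1$ contributes at least $\int_1^2\frac29(t-1)(2-t)^3dt=\frac1{90}$. The total exceeds **0.0452**.

**(B) Three large parts and one small part $a$.** Here $\Delta=(a-\xi)_+^2$. With $w=a-\xi$, the contribution is
$$8\int_0^1\frac{w^2\log(3-w)}{4-w}\int_w^1\frac{da}{a(4+w-a)}\,dw=8\int_0^1\frac{w^2\log(3-w)}{16-w^2}\log\frac4{w(3+w)}\,dw.$$
On $[0,1]$ we have $\log(3-w)\ge\log3-w/3-0.0722w^2$, and hence
$$\frac{16\log(3-w)}{16-w^2}\ge1.098-\frac w3-0.03w^2.$$
Also $\log\frac4{w(3+w)}\ge-\log w+\frac{1-w}4$. The contribution is thus at least
$$\tfrac12\big(1.098\cdot\tfrac{19}{144}-\tfrac13\cdot\tfrac3{40}-0.03\cdot\tfrac{29}{600}\big)>\mathbf{0.0592}.$$

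**(C) Two large parts and two small parts, with $\sigma>1$.** Here $u=\sigma-1$. Write the small parts as $u+z<1-z$, where $u,z>0$ and $u+2z<1$. By (6),
$$\int_0^{\sigma/2}\Delta\,d\xi=\frac{u^3+z^3}3+\frac{z^2(1-u-2z)}2.$$
The product of the large parts is at most $(7-u)^2/4$. So the contribution is at least
$$\iint\frac{32}{(1-z)(7-u)^2}\Big(\frac{u^2-uz+z^2}3+\frac1{u+z}\cdot\frac{z^2(1-u-2z)}2\Big)du\,dz.$$
The two polynomials have integrals $\frac1{72}$ and $\frac1{960}$, and centroids $(\frac{11}{20},\frac18)$ and $(\frac16,\frac14)$. Jensen gives at least $0.01220+0.00228>\mathbf{0.0144}$.

*Coordinates for four large parts.* Put $c=\sigma/2$, $\rho=2-c$, and $x_i=b_1+b_{i+1}-4+c$ for $i=1,2,3$. The conditions $b_i>1$ define the tetrahedron
$$\mathcal T:\quad |x_1+x_2|-\rho<x_3<\rho-|x_1-x_2|,$$
of volume $8\rho^3/3$. Lebesgue measure on $\mathcal T$ has marginal densities $2(\rho^2-x_1^2)$ and $2(\rho-\max(|x_1|,|x_2|))$. Since $db_1db_2db_3=dx/2$, the AM–GM inequality and (2) give
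$$dm\ge\frac{dc\,dm_\sigma(s)\,dx}{3(2-c/2)^4},\qquad v_0=\sum_{i=1}^3B_s(c+x_i). \tag{7}$$

**(D) At least two small parts, $\sigma<1$, and $j\in\{2,3,4\}$.** Here $u=0$, so $\Delta=v^2$.

For $j=2$, write the larger part as $4-\xi$ with $0<\xi<\sigma/2$. Lemma 4 gives $\int_{\rm even}B(\xi)^2dm_\sigma=\xi/2$. By Jensen, the contribution is at least
$$\int_0^1\frac{\sigma^2}{16}\cdot\frac{8\,d\sigma}{(4-\sigma/2)^2}\ge\frac1{6(29/8)^2}>0.0126.$$

For $j=3$, the partition $s$ is odd with at least three parts. Over such $s$, the integral of $B_s(\xi)^2$ is
$$k_\sigma(\xi)=\xi/2-\xi^2/\sigma\quad(0\le\xi\le\sigma/2),\qquad k_\sigma(\sigma-\xi)=k_\sigma(\xi). \tag{8}$$
Thus $\int_0^\sigma k_\sigma=\sigma^2/24$. Take the largest part to be $4-\xi$ with $0<\xi<\sigma$. Integrating out the other two large parts gives the density
$$\frac{8\log(3-\sigma+\xi)}{(4-\xi)(4-\sigma+\xi)}\ge\frac{8(\log3-(\sigma-\xi)\log\frac32)}{(4-\sigma/2)^2}.$$
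By symmetry of $k_\sigma$, we may replace $\xi$ by $\sigma/2$ on the right, which is then at least $\frac12\log3$. The contribution is at least $(\log3)/144>0.0076$.

For $j=4$, if some $b_i>4-\sigma$ then $v_0=0$. Otherwise $v=v_0$. Lemma 4 gives
$$\int_{\rm even}B(c+x)B(c+x')\,dm_\sigma=\tfrac12(c-\max(|x|,|x'|))_+.$$
Using the marginal densities, we obtain
$$\iint v_0^2\,dx\,dm_\sigma=3(\rho^2c^2-c^4/6)+8\rho c^3-4c^4=12c^2+4c^3-\tfrac{19}2c^4.$$
On $[0,\frac12]$ this polynomial has integral $0.503125$ and centroid greater than $0.37318$. By (7) and Jensen, the contribution exceeds $0.0155$.

The total for (D) exceeds **0.0357**.

**(E) Four large parts and two small parts, with $\sigma>1$.** Write the small parts as $c\pm d$, where $\frac12<c<1$ and $0<d<1-c$. Then $u=2c-1$ and $v_0=w_c-w_d$, where $w_r=\sum_i(r-|x_i|)_+$.

We discard the four corners $b_i>4-\sigma$ of $\mathcal T$, each of volume $1/3$. Outside them, $v=v_0$. In a corner, the three numbers $4-b_i-b_l$ with $l\ne i$ are each at most $u$, and their sum is at most $3u-1\le2u$. Since $0\le B_s(t)\le t_+$, we get $0\le v_0\le2u$ there. Hence the integral of $\Delta$ over the retained part of $\mathcal T$ is at least
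$$H(c,d)=\int_{\mathcal T}(v_0-u)^2dx-\tfrac43u^2.$$
For $r\le t\le\rho$, the marginal densities give
$$\int_{\mathcal T}w_r=6\rho^2r^2-r^4,$$
$$\int_{\mathcal T}w_rw_t=6\rho^2r^2t-2\rho^2r^3+12\rho r^2t^2-4r^2t^3-3r^4t+r^5.$$
Substituting, with $z=1-c$, we find
$$\int_0^zH(c,d)\,\mathrm dd=\tfrac43z+\tfrac{14}3z^2-16z^3+\tfrac{38}3z^4-\tfrac{292}{15}z^5+\tfrac{98}3z^6.$$
This polynomial is nonnegative on $[0,\frac12]$, with integral $169/960$ and centroid greater than $0.3163$. Also $dm_\sigma(s)=\mathrm dd/(c^2-d^2)\ge \mathrm dd/c^2$. By (7) and Jensen, the contribution is at least
$$\frac{169/960}{3(0.6837)^2(1.65815)^4}>\mathbf{0.0166}.$$

**(F) Five large parts and one small part $a$.** Write $b_i=1+z_i$, so that $\sum z_i=L:=3-a$. Here $u=a$, and (2) gives $v=B_{\{b_1,\dots,b_5\}}(4)$. Combining each pair with its complementary triple, we get
$$v=3a-\sum_{i<j<l}\int_{1-a}^1\mathbf 1[z_i+z_j+z_l<t]\,dt.$$
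The simplex of the $z_i$ has volume $L^4/24$. Each displayed condition cuts out volume $Lt^3/6-t^4/8$.

First bound $\prod b_i$ by $((8-a)/5)^5$, and then use $\Delta\ge2a(v-a)-a^2$. The contribution is at least $\frac1{15}\int_0^1(5/(8-a))^5P(a)\,da$, where
$$P(a)=\frac{aL^4}8-20\int_{1-a}^1\Big(\frac{Lt^3}6-\frac{t^4}8\Big)dt=a\big(\tfrac56+2w+w^2-w^3-\tfrac5{24}w^4\big),\quad w=1-a.$$
This polynomial is nonnegative, with integral $559/720$ and centroid greater than $0.591$. Jensen gives more than **0.0072**.

**(G) Three large parts and at least three small parts, with $1<\sigma<2$.** Restrict to $b_i<4-\sigma$ for all $i$. This is a triangle of area $2(2-\sigma)^2$, on which $b_i>\sigma$ and $v=0$. The integral of $u^2$ over $s$ is $k_\sigma(1)=(\sigma-1)(2-\sigma)/(2\sigma)$. Formula (8) applies because a partition of $\sigma$ with at least three parts, one of them large, has $B(1)=0$. By AM–GM and Jensen, the contribution is at least
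$$\int_1^2\frac{36(\sigma-1)(2-\sigma)^3}{\sigma(8-\sigma)^3}\,d\sigma\ge\frac{36/20}{(4/3)(20/3)^3}>\mathbf{0.0045}.$$

The seven bounds add up to
$$0.0452+0.0592+0.0144+0.0357+0.0166+0.0072+0.0045=0.1828.$$
This proves (4), and with it Proposition 5. ∎

## 3. Correlations of divisor sums of level $5/8$

We use the following combination of [P1, Theorem 3 and Corollary 18], in the arXiv numbering. See also [P2, Proposition 3.4].

**Lemma 6 (Pascadi).** *Let $R,S,N,C,D,H,L$ be $\gg1$ and at most $x^{O(1)}$, with $RS\gg L^2$ and $N\ll HL$. Let $\psi\in C_c^\infty(\mathbb R)$ and $g\in C_c^\infty(0,\infty)$ be fixed, and let $\vartheta\in\mathbb R$. Let $\mathcal R$ be a set of coprime pairs $r\sim R$, $s\sim S$. To each pair attach a number $|w_{r,s}|\le1$ and coprime integers $L_1,L_2\asymp L$, and put*
$$a_{n,r,s}=\sum_{\ell_1L_2-\ell_2L_1=n}\psi(\ell_1/H)\psi(\ell_2/H)e((\ell_1-\ell_2)\vartheta).$$
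*Then*
$$\Big|\sum_{(r,s)\in\mathcal R}w_{r,s}\sum_{|n|\sim N}a_{n,r,s}\sum_{(rd,sc)=1}g\Big(\frac cC\Big)g\Big(\frac dD\Big)e\Big(n\frac{\overline{rd}}{sc}\Big)\Big|^2\ll x^{o(1)}\,\#\mathcal R\,\mathcal A^2\mathcal I^2,$$
*where $\mathcal A^2=H(1+N/L)(1+H/L)$ and*
$$\mathcal I^2=D^2NR+\Big(1+\frac{C^2}{R^2SY}\Big)^{1/2}CS(C+DR)(RS+N),$$
$$Y=\max\Big(1,\frac{NH}{(H+L)LT}\Big),\qquad T=\min_{t\in\mathbb N}\,(t+H\|t\vartheta\|).$$

We have weakened the exponent $7/32$ to $1/2$. We have also bounded Pascadi's quantity $\sum_{n\sim N}|a_{n,r,s}|^2+N(H/L+H^2/L^2)$ by $O(\mathcal A^2)$. This is valid because $O(H(1+N/L))$ pairs $(\ell_1,\ell_2)$ are involved, and each $n$ has $O(1+H/L)$ representations.

The next estimate is a fixed-shift analogue of the range given by Watt's mean value theorem [W].

**Proposition 7.** *Fix $0<\varpi<1/2$. Let $q\ge1$, $h\ne0$ and $b$ be integers, and suppose $Q=2q|h|\le x$. Let $\alpha,\alpha'$ be sequences supported in $[1,x^{1/8}]$, and let $\beta,\beta'$ be supported in $[1,x^{1/2-\varpi}]$. Suppose all four are bounded by $x^{o(1)}$ and supported on integers coprime to $qh$. Then*
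$$\sum_{(ad,a'c)=1}\alpha_a\beta_d\alpha'_{a'}\beta'_c\Bigg(\sum_{\substack{n\equiv b\ (q)\\ ad\mid n,\ a'c\mid n+h}}\Phi\Big(\frac nx\Big)-\frac{x}{qada'c}\Bigg)\ll Q^{O(1)}x^{1-\varpi/5}.$$

*Proof.* Write $\preceq$ for an inequality up to a factor $Q^{O(1)}x^{o(1)}$. Restrict $a,a',c,d$ to dyadic ranges of sizes $A,A',C,D$, and to fixed classes modulo $q$. By symmetry between $n$ and $n+h$, assume $C\le D$. Put
$$P=AA'\ll x^{1/4},\qquad H_0=PCD/x\ll Px^{-2\varpi}.$$

*Poisson summation.* The bracket equals
$$\sum_{\ell\ne0}e\Big(\frac{\ell b\,\overline{ada'c}}q-\frac{\ell h\,\overline{qad}}{a'c}\Big)\int\Phi\Big(\frac{tqada'c}x\Big)e(-\ell t)\,dt.$$
Here $t\asymp1/(qH_0)$, and the terms with $|\ell|>x^{o(1)}qH_0$ are negligible. Split $\ell$ smoothly into dyadic ranges, and separate the variables in $\Phi$ by Mellin inversion. Then rename $-h\ell$ as $\ell$, detecting divisibility by $h$ with additive characters.

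It now suffices to show $\mathcal S\preceq PCDx^{-\varpi/4}$ for sums
$$\mathcal S=\sum_{(ad,a'c)=1}\alpha_a\beta_d\alpha'_{a'}\beta'_c\sum_\ell\psi(\ell/H)e(\ell\vartheta)e\Big(\frac{\ell\,\overline{qad}}{a'c}\Big),$$
with new coefficients of the same kind. Here $1\ll H\preceq H_0$, and $\vartheta$ is within $O(1/H_0)$ of a fraction with denominator $q|h|$. In particular, $T\preceq1$.

*Cauchy–Schwarz.* Colour the primes red or blue independently and uniformly at random. Then
$$\mathbf 1_{(a,a')=1}=2^{\omega(a)+\omega(a')}\,\mathbb P(\text{all primes of $a$ are red and all primes of $a'$ are blue}).$$
So we may assume that every $a$ in the support is coprime to every $a'$ in the support.

Apply Cauchy–Schwarz in $c,d$ with a smooth majorant. This gives $|\mathcal S|^2\preceq CD\,\mathcal U$, where $\mathcal U$ is the expanded square, with variables $a_i,a_i',\ell_i$ for $i=1,2$. It suffices to prove
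$$\mathcal U\preceq P^2CDx^{-\varpi/2}. \tag{9}$$
Put
$$r=q[a_1,a_2],\qquad s=[a_1',a_2'],\qquad L_i=\frac{a_ia_i'}{(a_1,a_2)(a_1',a_2')}.$$
Then $(r,s)=(L_1,L_2)=1$. The conditions on $c,d$ are exactly $(rd,sc)=1$. The Kloosterman phase is $e(n\overline{rd}/(sc))$, where $n=\ell_1L_2-\ell_2L_1$.

The terms with $n=0$ satisfy $\ell_1a_2a_2'=\ell_2a_1a_1'$. By the divisor bound, they contribute $\preceq HPCD\preceq P^2CDx^{-2\varpi}$.

*The terms with $n\ne0$.* Restrict $|n|$, $r$, $s$ and the two greatest common divisors to dyadic ranges. Let $G$ be the size of the product of these two divisors. Then
$$L=P/G,\qquad R\preceq A^2,\qquad S\ll A'^2,\qquad RS\asymp qP^2/G\gg L^2,\qquad N\ll HL\preceq RS.$$
There are $O(P^2/G)$ quadruples $(a_1,a_2,a_1',a_2')$, and each pair $(r,s)$ comes from $x^{o(1)}$ of them. We can therefore split the sum into $x^{o(1)}$ sums covered by Lemma 6, each with $\#\mathcal R\ll P^2/G$.

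Since $N\ll HL$ and $H+L\preceq P$, we have $\mathcal A^2\preceq H_0^2G$. Treating $N\le L$ and $N>L$ separately gives $\mathcal A^2/Y\preceq(H+L)^2/L\preceq PG$. Hence
$$\mathcal A^2Y^{-1/2}\preceq H_0GP^{1/2}.$$
Since $C\le D\ll x^{1/2-\varpi}$,
$$\mathcal I^2\preceq D^2R^2S^2+C^2DRS^{3/2}Y^{-1/2}\preceq x^{2-2\varpi}+C^2DA'P^2Y^{-1/2}.$$
Consequently
$$\#\mathcal R\,\mathcal A^2\mathcal I^2\preceq(P^2CD)^2\Big(x^{-2\varpi}+\frac{P^{3/2}A'C}x\Big)\preceq(P^2CD)^2x^{-\varpi}.$$
This proves (9). ∎

## 4. Primes in two of three blocks

**Theorem 8.** *There are $K\in\mathbb N$ and $\varepsilon\in(0,\frac12)$ with the following property. For every large $x$ there is a number $Z$, equal to $1$ or to a prime $\gg\log\log x$, for which the following holds with*
$$W=\prod_{p\le\varepsilon\log x,\ p\ne Z}p.$$
*Let $\mathcal H_1,\mathcal H_2,\mathcal H_3$ be disjoint sets of $K$ integers in $[1,\log^2x]$. Suppose that $(b+h,W)=1$ for every $h$ in their union. Then for some $n\in[x,2x]$ with $n\equiv b\pmod W$, at least two of the sets $n+\mathcal H_j$ contain a prime.*

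Write the union as $\{h_1,\dots,h_k\}$, where $k=3K$. We choose parameters in the order
$$\gamma,\ \ell_0,\ \theta,\ \eta,\ \delta,\ K,\ \kappa,\ \varepsilon,$$
and then let $x\to\infty$. All estimates are uniform in $b$ and the $h_i$.

### 4.1. Two standard inputs

Put $\langle d\rangle=8\log d/\log x$ and $\tau(n)=\{\langle p\rangle:p\mid n\}$. A partition is *$\alpha$-rough* if all its parts exceed $\alpha$. An integer $n$ is $\alpha$-rough if $\tau(n)$ is. Let
$$V(\alpha)=\log x\prod_{\langle p\rangle\le\alpha}(1-1/p)\asymp1/\alpha.$$

*The fundamental lemma* [K, Theorem 19.1]. For any set of primes with $\langle p\rangle\le\alpha\le\ell_0/2$, there are upper and lower sieve weights, bounded by $1$ and supported on $\langle d\rangle\le\ell_0$. In any fixed sieve dimension, their main terms have relative error $O(E(\alpha))$, where $E(\alpha)=(\ell_0/\alpha)^{-\ell_0/(2\alpha)}$. We will use that
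$$e^{O(1/\alpha)}E(\alpha)\to0\qquad(\alpha\to0). \tag{10}$$

*Bombieri–Vinogradov with the modulus $W$* ([BFM, Theorem 4.2] and [Me, §2]). Fix $\eta,A>0$, and let $\varepsilon$ be small enough. There is $Z\le x^{o(1)}$ as in Theorem 8 such that
$$\sum_{\substack{q\le x^{1/3}\\ W\mid q,\ (q,Z)=1}}\max_{(a,q)=1}\Big|\sum_{n\equiv a\ (q)}\Lambda_0(n)-\frac1{\varphi(q)}\sum_n\Lambda_0(n)\Big|\ll\frac{x}{\varphi(W)\log^Ax}. \tag{11}$$
Here $\Lambda_0$ may be $\Lambda\mathbf 1_{[1,x']}$ with $x'\asymp x$. It may also be the convolution of $\log p$, restricted to primes $p\le A_1$, with a bounded sequence supported on $\eta$-rough integers of size $\asymp x/A_1$. In that case we require $x^{\eta/8}\ll A_1\ll x^{1-\eta/8}$.

### 4.2. The truncated weight

Let $\nu_\gamma=B(1)B(\gamma)/\gamma$. By Lemma 4, $\nu_\gamma\to\nu$ in $L^1(m)$ as $\gamma\to4$. Let $f$ be $\nu_\gamma$ restricted to $\eta$-rough partitions, and put
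$$M=\int f\,dm,\qquad M^-=\int f^-dm.$$
By Proposition 5, we can fix $\gamma<4$ and $c_0>0$ so that, for all small $\eta$,
$$M\ge1,\qquad M+3M^-\le3-c_0. \tag{12}$$

Write $f(n)=f(\tau(n))$. Then $f(p)=1$ for primes $p\ge x$. On squarefree $\eta$-rough integers, $f$ agrees with
$$f^\sharp(n)=\sum_{\substack{ad\mid n\\ a,d\ \eta\text{-rough}}}\lambda(a,d),$$
where
$$\lambda(a,d)=\frac{\mu(a)\mu(d)}\gamma(1-\langle a\rangle)_+\sum_{r\mid a}\mu(r)(\gamma-\langle r\rangle-\langle d\rangle)_+.$$
For $n\le3x$ we have $|f^\sharp(n)|\le e^{O(1/\eta)}$. Put $\mathcal L=\sum\lambda(a,d)/(ad)$, summed over $\eta$-rough $a,d$.

By the prime number theorem, for any function $g$ that is Lipschitz for each fixed number of parts,
$$\frac{\log x}x\sum_{n\ \alpha\text{-rough}}\Phi(n/x)\,g(\tau(n))\longrightarrow\int_{\alpha\text{-rough}}g\,dm. \tag{13}$$
Take $g=\nu_\gamma$ and $\alpha=\eta$, and evaluate the left side also by the fundamental lemma. This gives
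$$V(\eta)\mathcal L=M+O(e^{O(1/\eta)}E(\eta))+o(1). \tag{14}$$

### 4.3. Averages over rough tuples

For $0<\kappa<\eta$, define
$$\mathbf E\,G=\frac Wx\Big(\frac{\varphi(W)\log x}W\Big)^k\sum_{\substack{n\equiv b\ (W)\\ \text{all }n+h_i\ \kappa\text{-rough}}}\Phi(n/x)\,G(n).$$
We write $\approx$ when the difference tends to zero on letting $x\to\infty$ and then $\kappa\to0$. Here $\varepsilon$ is always small enough in terms of $\kappa$.

A *short sum of level $\ell$* is a function $g(n)=\sum_{d\mid n}\lambda_d$ with two properties:

- The coefficients are supported on $\langle d\rangle\le\ell$, with $\kappa<\langle p\rangle\le\eta$ for all $p\mid d$.
- They are bounded by a fixed multiple of a fixed power of the divisor function, independently of $\kappa$ and $x$.

Thus $|g(n)|\le e^{O(1/\kappa)}$ for $n\le3x$. Put $[g]=V(\kappa)\sum_d\lambda_d/d$.

**Lemma 9.** *Let $\ell_0$ be small enough in terms of $\gamma$. Let $g_1,\dots,g_k$ be short sums whose levels add up to at most $3\ell_0$. Then:*

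(a) $\mathbf E\prod_ig_i(n+h_i)\approx\prod_i[g_i]$.

(b) $\mathbf E\,f^\sharp(n+h_1)f^\sharp(n+h_2)\prod_ig_i(n+h_i)\approx\mathcal L^2\prod_i[g_i]$.

(c) *If $\chi$ is $f$, $f^-$, $f^2$ or the indicator of the primes, then*
$$\mathbf E\,\chi(n+h_1)\prod_{i\ge2}g_i(n+h_i)\approx\Big(\int\chi\,dm\Big)\prod_{i\ge2}[g_i].$$
*For the indicator of the primes, the integral is $1$.*

*Proof.* Let $\omega_p$ be the number of classes occupied by the $h_i$ modulo $p$. The least prime not dividing $W$ tends to infinity, and $\omega_p=k$ for all but $O(k^2)$ such primes. Therefore
$$\prod_{p\nmid W,\ \langle p\rangle\le\kappa}\Big(1-\frac{\omega_p}p\Big)=(1+o(1))\Big(\frac{W\,V(\kappa)}{\varphi(W)\log x}\Big)^k. \tag{15}$$

*Parts (a) and (b).* Replace the condition of $\kappa$-roughness by the upper sieve of level $\ell_0$ for $\prod_i(n+h_i)$, using the primes in (15). The other factors are bounded by $e^{O(1/\kappa)}$. Comparing the upper and lower sieves shows that the normalized error is $O(e^{O(1/\kappa)}E(\kappa))+o(1)$. This is acceptable by (10).

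Expand the sieve and the $g_i$. Divisors attached to different $n+h_i$ must be coprime, because their prime factors exceed $|h_i-h_j|$. We obtain $x^{O(\ell_0)}$ progressions, each with modulus $q\le x^{\ell_0}$. In (a), we count the integers in each progression directly.

In (b), the divisors occurring in $f^\sharp$ are coprime to $q(h_1-h_2)$. The function $(\gamma-|t|)_+$ has an integrable Fourier transform, which separates $a$ from $d$ in $\lambda(a,d)$. Proposition 7 applies with $\varpi=(4-\gamma)/8$. The total error is $O(x^{1-\varpi/5+O(\ell_0)})$, which is negligible for small $\ell_0$.

In both main terms, removing the coprimality conditions costs $x^{-\kappa/8+o(1)}$ after normalization. The sums then factor, and (15) gives (a) and (b).

*Part (c).* First we check that (11) holds for $\Phi(n/x)\chi(n)$. For the primes, this follows by partial summation. In the other cases, integers with a repeated prime factor are negligible. Write the remaining integers as $p_1\cdots p_r$ with $r=O(1/\eta)$, and split each $p_i$ into intervals of ratio $1+\log^{-B}x$. On each box, $\Phi\chi/\log p_1$ is constant up to $O(\log^{-B}x)$, since $\chi$ is Lipschitz. For $r\ge2$, each box gives a difference of two convolutions allowed in (11). Taking $B$ large, and then $A$ large, proves the claim.

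By an upper bound sieve, dropping the conditions $Z\nmid n+h_i$ for $i\ge2$ costs $O_\kappa(1/Z)=o(1)$ when $Z>1$. Now sieve $\prod_{i\ge2}(n+h_i)$ as before, omitting $Z$, and expand. Non-reduced classes for $n+h_1$ contribute nothing, since $\chi$ is supported on $\eta$-rough integers. The local sieve density is therefore $(\omega_p-1)/(p-1)$.

Each modulus $q$ occurs with total weight $O_\kappa(k^{\omega(q/W)})$. Cauchy–Schwarz and the trivial bound $O(x/\varphi(q))$ remove this weight, so (11) controls the errors. Finally,
$$1-\frac{\omega_p-1}{p-1}=\frac{1-\omega_p/p}{1-1/p},$$
so (13) and (15) give the stated main term. ∎

### 4.4. The Maynard–Tao weight

Let $\theta>0$ be small in terms of $c_0$. Choose $\eta$ so small that every error of the form $e^{O(1/\eta)}E(\eta)$, in (14) and below, is at most $\theta$. These errors come from one-dimensional sieves and do not depend on $k$. Fix $0<\delta<\min(\eta,\ell_0/2)$.

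We follow the construction of [May]. All $L^2$ norms use the measure $8\,dt$ in each coordinate. Let $g(t)=c/t$ on $[t_0,\delta/2]$, and zero elsewhere, with $\|g\|=1$. Put
$$T=\log\frac{\delta}{2t_0},\qquad \pi_0=\Big(\int g\,dt\Big)^2=c^2T^2,\qquad K=\Big\lfloor\frac{\theta\delta}{48c^2T}\Big\rfloor,\qquad U=K\pi_0.$$
As $t_0\to0$, we have $c^2\asymp t_0$ and $U\asymp\theta\delta T\to\infty$. Choose $t_0$ so that $\int f^2dm\le\theta U$.

Let $F=\prod_ig(t_i)\,\mathbf 1[\sum t_i\le\delta]$. Write $F_i=\int F\,dt_i$ and $F_{ij}=\iint F\,dt_i\,dt_j$. Under the probability density $\prod_i8g(t_i)^2$, the mean of $\sum t_i$ is $8kc^2T\le\theta\delta/2$. So $\sum t_i\le\delta/2$ with probability at least $1-\theta$. Since each $t_i\le\delta/2$, we obtain
$$\|F\|^2=1+O(\theta),\qquad\|F_i\|^2=(1+O(\theta))\pi_0,\qquad\|F_{ij}\|^2\le(1+O(\theta))\pi_0^2. \tag{16}$$
The constants in $O(\theta)$ are absolute, here and below. By approximation in $L^2$, replace $F$ by a finite linear combination of indicators of boxes inside the simplex $\sum t_i\le\delta$, keeping (16).

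On the support of $\mathbf E$, define
$$\Psi(n)=\int F(t)\prod_iB'_{\tau(n+h_i)}(t_i)\,dt.$$
Define $\Psi_i$ and $\Psi_{ij}$ in the same way from $F_i$ and $F_{ij}$, omitting the corresponding coordinates. If $n+h_i$ is $\eta$-rough, then $\Psi=\Psi_i$. If $n+h_j$ is also $\eta$-rough, then $\Psi=\Psi_{ij}$.

The squares of these functions are finite combinations of products of short sums, of total level at most $2\delta$. Each factor has the form $B[\phi_1]B[\phi_2]$, where $\phi_1,\phi_2$ are indicators of intervals. By the fundamental lemma, (13) and (3), its mean $[\,\cdot\,]$ is $\approx8\int\phi_1\phi_2$. Lemma 9(a) and (c) therefore give
$$\mathbf E\Psi^2\approx\|F\|^2,\qquad\mathbf E\,\chi(n+h_i)\Psi^2\approx\|F_i\|^2\int\chi\,dm. \tag{17}$$

We claim also that, for $i\ne j$,
$$\mathbf E\,f(n+h_i)f(n+h_j)\Psi^2\approx(M^2+O(\theta))\|F_{ij}\|^2. \tag{18}$$
We may replace $\Psi$ by $\Psi_{ij}$, and ignore integers divisible by $p^2$ with $\langle p\rangle>\eta$. Let $\rho^\pm$ be the upper and lower sieve sums of level $\ell_0$ for the primes with $\kappa<\langle p\rangle\le\eta$. Then $[\rho^\pm]=V(\eta)(1+O(E(\eta)))$.

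Replace each $f$ by $f^\sharp\rho^+$. The pointwise error is at most
$$e^{O(1/\eta)}\Big((\rho^+-\rho^-)(n+h_i)\,\rho^+(n+h_j)+\rho^+(n+h_i)\,(\rho^+-\rho^-)(n+h_j)\Big)\Psi_{ij}^2.$$
By Lemma 9(a), its average is $\approx O(\theta)\|F_{ij}\|^2$. By Lemma 9(b), the new main term is $\approx(\mathcal L[\rho^+])^2\|F_{ij}\|^2$. Together with (14), this proves (18).

### 4.5. Proof of Theorem 8

Take $\kappa$, and then $\varepsilon$, small enough that the errors implicit in (17) and (18) are at most $\theta\pi_0^2$ for large $x$. Choose $n$ at random according to the expectation $\mathbb EG=\mathbf E(G\Psi^2)/\mathbf E\Psi^2$. For one block $\mathcal H_j$, put
$$X=\#\{h\in\mathcal H_j:n+h\text{ is prime}\},\qquad Y=\sum_{h\in\mathcal H_j}f(n+h),\qquad Y'=\sum_{h\in\mathcal H_j}f^-(n+h).$$
Since $f=1$ at primes, $X\le Y+Y'$. By (16) and (17),
$$\mathbb EX=(1+O(\theta))U,\qquad\mathbb EY=(M+O(\theta))U,\qquad\mathbb EY'=(M^-+O(\theta))U.$$
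Using (18) for the off-diagonal terms,
$$\mathbb EY^2\le(M^2+O(\theta))U^2+O\Big(U\int f^2dm\Big).$$
Hence $\operatorname{Var}Y\ll\theta U^2$.

Let $E_j$ be the event $X>0$. Then
$$\mathbb EX\le\mathbb E(Y\mathbf 1_{E_j})+\mathbb EY'\le\mathbb P(E_j)\,\mathbb EY+\sqrt{\operatorname{Var}Y}+\mathbb EY'.$$
By (12), for $\theta$ small enough,
$$\mathbb P(E_j)\ge\frac{1-M^-}M-O(\sqrt\theta)>\frac13.$$
So $E_1,E_2,E_3$ cannot be pairwise disjoint. ∎

## 5. Consequences

### Proof of Theorem 1

We use an Erdős–Rankin construction, as in [BFM]. Assume $0=\beta_1<\beta_2<\beta_3$. Put $y=\varepsilon\log x$ and $z=(\beta_3+2)\log x$. Let $\mathcal H_j$ consist of $K$ primes of size $(\beta_j+1+o(1))\log x$, and let $\mathcal H$ be the union.

We construct $b$ modulo $W$ so that, for $1\le t\le z$, we have $(b+t,W)=1$ exactly when $t\in\mathcal H$. Fix $P_1>\max(3K+1,2z/y)$ and a large constant $P_2$.

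1. For $p\mid W$ with $p\le y/2$ and $p\notin(P_1,P_2]$, take $b\equiv0\pmod p$. The surviving $t$ are the primes in $(y/2,z]$, together with $(\log y)^{O(1)}$ integers composed of $Z$ and primes in $(P_1,P_2]$.

2. For $P_1<p\le P_2$, choose any nonzero class for $b$ outside $-\mathcal H$. By the prime number theorem in progressions, the number of survivors is at most
$$(1+o(1))\frac z{\log z}\prod_{P_1<p\le P_2}\Big(1-\frac1{p-1}\Big).$$
This is less than $y/(4\log y)$ if $P_2$ is large enough.

3. To each survivor $t\notin\mathcal H$, assign its own prime $p\mid W$ in $(y/2,y]$ that divides no $t-h$ with $h\in\mathcal H$. Take $b\equiv-t\pmod p$. This is possible because at most $3K$ primes are excluded for each $t$. For the unused primes, choose any class outside $-\mathcal H$.

Theorem 8 gives $n\in[x,2x]$ such that two of the blocks $n+\mathcal H_j$ contain primes. All primes in $(n,n+z]$ lie in $n+\mathcal H$. So there are two consecutive primes in different blocks. Their difference is $(\beta_j-\beta_i+o(1))\log x$ for some $i<j$. One pair $(i,j)$ occurs for arbitrarily large $x$, and then $\beta_j-\beta_i\in J$. ∎

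### Proof of Corollary 2

Let $A=(0,\infty)\setminus J$. Theorem 1 says that $A\cap(A+t)=\emptyset$ for every $t\in A$.

If $t\in A$, then $J$ and $t-J$ together cover $(0,t)$. Hence $\operatorname{meas}(J\cap[0,t])\ge t/2$. The first assertion follows by letting $t$ tend to $\sup(A\cap[0,T])$, and is trivial if that set is empty.

For the second assertion, we use a standard Kronecker factor argument. Let
$$\alpha=\limsup_{T\to\infty}\ \sup_X\ \operatorname{meas}(A\cap[X,X+T])/T.$$
By averaging, every finite set $F\subset\mathbb R$ has a translate containing at least $\alpha\#F$ elements of $A$. Adjoining such translations in countably many steps gives a countable $\mathbb Q$-subspace $G\subset\mathbb R$ in which $A\cap G$ has upper Banach density $\alpha'\ge\alpha$.

The ergodic correspondence principle (see [BBF]) gives an ergodic $G$-action $(T_t)$ on a probability space and a set $\Omega$ with
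$$\mathbb P(\Omega)=\alpha',\qquad \mathbb P(\Omega\cap T_t\Omega)=0\quad(t\in A\cap G).$$
The Kronecker factor is a compact abelian group $\mathcal K$, with a homomorphism $\pi:G\to\mathcal K$ of dense image. Since $G$ is divisible, $\mathcal K$ is connected.

Let $g$ be the conditional expectation of $\mathbf 1_\Omega$ on $\mathcal K$. Let $\phi$ be its autocorrelation, which is continuous. By Wiener's lemma, $\mathbb P(\Omega\cap T_t\Omega)-\phi(\pi t)$ has mean square zero along every Følner sequence. Also, $\pi t$ is equidistributed along every such sequence. It follows that $\alpha'$ is at most the Haar measure of $\{\phi=0\}$.

The set $\{g>0\}$ has measure at least $\alpha'$. The convolution form of Kneser's inequality for connected groups (see [T]) shows that $\{\phi>0\}$ has measure at least $\min(1,2\alpha')$. Thus $\alpha'\le1-\min(1,2\alpha')$, which gives $\alpha\le1/3$. ∎

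### Proof of Theorem 3

Suppose that $\mathcal H_1<\mathcal H_2<\mathcal H_3$ are fixed sets of $K$ positive integers whose union $\mathcal H$ is admissible. For large $x$, choose $b$ as in Theorem 8 so that each $b+t$, with $1\le t\le\max\mathcal H$ and $t\notin\mathcal H$, is divisible by its own fixed large prime. Theorem 8 then shows that some difference between elements of distinct blocks is a Polignac number.

Let $Q=\prod_{p\le3K}p$. Form a graph on the integers in $[1,Y]$ coprime to $Q$, joining two when their difference is not a Polignac number. Any $3K$ vertices form an admissible set. So the graph has no complete tripartite subgraph with ordered parts of size $K$.

The graph therefore has $o(Y^3)$ triangles. Otherwise, some three disjoint intervals would carry $\gg Y^3$ triangles with one vertex in each, and Erdős's theorem on dense hypergraphs [E2] would give such a subgraph. By supersaturation for Mantel's theorem, at least a proportion $1/2-o(1)$ of the pairs of vertices differ by a Polignac number.

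For even $h\le Y$, the number of pairs of vertices with difference $h$ is
$$2(Y-h)\Big(\frac{\varphi(Q)}Q\Big)^2\mathfrak s(h)+O(Q),$$
where
$$\mathfrak s(h)=\prod_{\substack{2<p\le3K\\p\mid h}}\frac p{p-1}\prod_{\substack{2<p\le3K\\p\nmid h}}\frac{p(p-2)}{(p-1)^2}.$$
Choose an even $h\le Y$ with probability proportional to $Y-h$. As $Y\to\infty$, the mean of $\mathfrak s$ tends to $1$, and its variance tends to
$$\prod_{2<p\le3K}\big(1+(p-1)^{-3}\big)-1<0.16.$$
Let $\delta_Y$ be the probability that $h$ is a Polignac number. By Cauchy–Schwarz,
$$\tfrac12-o(1)\le\delta_Y+0.4\sqrt{\delta_Y(1-\delta_Y)}.$$
Hence $\delta_Y>0.31$ for large $Y$. Since $1/h=2\int_h^\infty(Y-h)Y^{-3}\,dY$, averaging over $Y$ with respect to $dY/Y$ gives the logarithmic density bound. ∎
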